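# Almost sure small-scale creation for the two-dimensional Euler equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yudovich conjectured that vorticity gradients grow without bound for a "substantial set" of planar ideal flows. Alazard and Said recently proved unboundedness for a dense $G_\delta$ set of data, without a rate. We prove the conjecture on the torus in two further senses: with probability one, and on an open dense set. For Gaussian data with a power-law spectrum, Sobolev norms strictly below the regularity of the data almost surely grow at least polynomially. For an open dense set of Lipschitz vorticities, $\|\nabla\omega(t)\|_{L^\infty}\to\infty$ as $t\to\infty$. The proof turns the lacunary-data method of Li, Yu and Zhu into a long-time argument and combines it with a new winding inequality for area-preserving maps.

## 1. Introduction

We consider
$$
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega(0)=\omega_0
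$$
on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. All spaces of vorticities consist of real functions with mean zero. The flow of $u$ is $\Phi_t$, and $B^s_p$ abbreviates the Besov space $B^s_{p,\infty}$.

Yudovich's conjecture, as formulated in [18], says that there is a "substantial set" of flows whose vorticity gradients grow without bound.

### Previous results

Fast growth is known for specially constructed data in various domains (Denisov [8], Kiselev–Šverák [13], Zlatoš [22], Chen–Zhang [6]). Growth for open sets of data is known near stable steady states (Nadirashvili [19], Drivas–Elgindi–Jeong [9], Jeong–Yao–Zhou [12]). Koch [14] showed that unbounded $D\Phi_t$ causes instability of the vorticity. Building on Shnirelman [21], Said [20] proved $t^{1/3}$ growth of a data-dependent higher norm of the flow map.

The strongest result on the whole phase space is due to Alazard and Said [1]. They prove:

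* $\sup_t\|D\Phi_t\|_{L^\infty}=\infty$ for every nonzero $\omega_0\in H^s$, $s>1$;
* $\sup_t\|\omega(t)\|_X=\infty$ for a dense $G_\delta$ set of data in $X=H^s$ ($s>1$), $W^{1,p}$ ($p>2$) or $C^1$.

These theorems give no rate, and they allow the norm to return to a bounded range infinitely often. Moreover, a dense $G_\delta$ set can have probability zero.

For Gaussian data, Bedrossian and Latocca [5] conjectured that $\mathbb E\|\omega(t)\|_{H^\sigma}\to\infty$ and that orbits are almost surely not precompact in $L^2$. They described both statements as far out of reach. What has been proved is that these Gaussian measures are not invariant, apart from steady cases [5, 16]. To my knowledge, almost sure unboundedness of a Sobolev norm was not known for any of them.

### New results

We say that a solution *escapes in $X$ with exponent $\beta$* if
$$
\lim_{t\to\infty}\|\omega(t)\|_X=\infty
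\quad\text{and}\quad
\operatorname{meas}\{t\in[0,T]:\|\omega(t)\|_X\le T^\gamma\}=o(T)\ \text{ for every }\gamma<\beta .
$$

Let
$$
G(x)=\sum_{m\in\mathbb Z^2\setminus\{0\}}a_mg_me^{im\cdot x},
$$
where $a_m=a_{-m}\ge0$ and the $g_m$ are standard complex Gaussians, independent except that $g_{-m}=\overline{g_m}$. If $a_m=|m|^{-s-1+o(1)}$, then almost surely $G\in H^\sigma\cap B^\sigma_\infty$ for every $\sigma<s$.

**Theorem A (Gaussian data).** *Let $\omega_0=G$.*

*(i) Suppose $s>1$ and $a_m=|m|^{-s-1+o(1)}$. For each $\gamma<s/3$ there is $\sigma=\sigma(s,\gamma)\in(1,s)$ such that, almost surely,*
$$
\sup_{0\le t\le T}\|\omega(t)\|_{H^\sigma}\ge T^\gamma\qquad\text{for all large }T.
$$
*For any $s>0$, the same holds with the Hölder–Zygmund norm $B^\sigma_\infty$ and some $\sigma\in(0,s)$.*

*(ii) Suppose $s>1$ and $a_m\asymp|m|^{-s-1}$. Almost surely, $\omega_0\in B^s_2$ and the solution escapes in $B^s_2$ with exponent $s/3$. The law of $G$ is singular with respect to every Euler-invariant Borel probability measure on $H^\sigma$, $1<\sigma<s$.*

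The next theorem uses the lacunary series
$$
F_r(x)=\sum_{j\ge0}2^{-jr}\big(\epsilon_{j,1}\cos 2^jx_1+\epsilon_{j,2}\cos 2^jx_2\big),
$$
where the $\epsilon_{j,\nu}$ are independent fair signs.

**Theorem B (prevalence).** *Let $(X,s,p)$ be $(H^s,s,2)$ with $s>1$, or $(W^{1,p},1,p)$ with $2<p<\infty$, or $(C^k,k,\infty)$ with $k\ge1$. For each $0<\gamma<s/3$ there is $\delta>0$ with the following property. For every $f\in X$ and $\varepsilon\ne0$, the solution with $\omega_0=f+\varepsilon F_{s+\delta}$ almost surely satisfies*
$$
\sup_{0\le t\le T}\|\omega(t)\|_{B^{s-\delta}_p}> T^\gamma\qquad\text{for all large }T. \tag{1}
$$
*Thus (1) is prevalent in $X$ in the sense of [11]. If $f$ is smooth, (1) holds for every choice of signs. Finally, the data for which $\|\omega(t)\|_{B^{s-\delta}_p}>t^\gamma$ at arbitrarily large times form a dense $G_\delta$ subset of $X$.*

The last assertion strengthens the genericity theorems of [1] on the torus: it has a rate, and the growing norm is weaker than the norm of $X$.

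**Theorem C (an open dense set).** *Let $X=C^{k,\alpha}$ with $k\ge0$ and $0<\alpha\le1$, and put $s=k+\alpha$. For all $\omega_0$ in an open dense subset of $X$, the solution escapes in $X$ with exponent $s/3$. In particular, $\lim_{t\to\infty}\|\nabla\omega(t)\|_{L^\infty}=\infty$ for an open dense set of Lipschitz vorticities.*

These results rest on a statement about every solution. Write $Q(t)=\|D\Phi_t\|_{L^2}$, and let $\Pi$ be the pressure.

**Theorem D (deformation).** *For every nonzero Hölder continuous $\omega_0$, we have $Q(t)\to\infty$ as $t\to\infty$. With an absolute constant $C$,*
$$
\operatorname{meas}\{t\ge0:Q(t)\le\lambda\}\le C\,\frac{\|\omega_0\|_{L^\infty}}{\|\omega_0\|_{L^1}^2}\,\lambda^3\sqrt{\log2\lambda}\qquad(\lambda\ge1), \tag{2}
$$
$$
\int_0^t\|\Delta\Pi(\tau)\|_{L^1}^2\,d\tau\le C\|\omega_0\|_{L^\infty}^3\,Q(t)\sqrt{\log 2Q(t)}. \tag{3}
$$

If the time averages of $\|\Delta\Pi\|_{L^1}^2$ stay bounded below, (3) gives $Q(t)\gtrsim t/\sqrt{\log t}$. The proofs then show that the norms in Theorems A(ii) and C are at least $t^{s-o(1)}$ at all large times.

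The data in Theorems A–C have finite, arbitrarily high, regularity. We do not treat generic $C^\infty$ data, nor do we claim that $s/3$ is optimal. The conjectures of [5] remain open as stated there. Theorem A(ii) and Fatou's lemma give the first of them for power-law spectra with $B^s_2$ in place of $H^\sigma$.

### Method

Li, Yu and Zhu [15] proved ill-posedness of Camassa–Holm type equations in $B^s_{p,\infty}$ with a lacunary datum that saturates the norm at every dyadic scale. For each time they choose a suitable dyadic block. On that block transport dominates, while the commutator and the nonlocal terms are of lower order. Their block detects translation at times $t\sim2^{-n}$.

We use the same principle at large times. We move the blocks with the fluid particles, so that they detect strain instead of translation. The moving blocks are wave packets of the kind used in short-wave stability theory [10]. Since the datum is rough at every scale, one fixed solution registers the deformation at every time.

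To prove that deformation occurs, we use the rotation virial of Alazard and Said [1]. We combine it with a new bound for the winding of a map in terms of its Dirichlet energy. The use of holomorphic deformations to control rotation comes from Astala, Iwaniec, Prause and Saksman [3].

## 2. Notation and classical tools

The torus carries its normalized measure. We write $|E|$ for the measure of a set, $\langle f\rangle$ for the mean, and $\|f\|_p$ for the $L^p$ norm. Matrices carry the operator norm, so $|A^{-1}|=|A|\ge1$ for $A\in SL_2(\mathbb R)$.

Fix a radial $\chi\in C_c^\infty(B(0,1/4))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1/8)$. Define
$$
P_K=\chi(D/K),\qquad \Delta_j^\nu=\chi(2^{-j}D-e_\nu)\qquad(K>0,\ j\ge0,\ \nu=1,2).
$$

**Besov spaces and well-posedness** [4, 17]. Suppose
$$
2\le p\le\infty,\qquad \sigma>2/p,\qquad 0<\kappa<\min(1,\sigma-2/p). \tag{4}
$$
Then $B^\sigma_p\subset C^\kappa$. If $\|\omega\|_{B^\sigma_p}\le M$, then for all $K>0$,
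$$
\begin{gathered}
\|u\|_{C^{1,\kappa}}\le CM,\qquad \|\nabla P_K\omega\|_\infty\le CMK^{1-\kappa},\\
\|\omega-P_K\omega\|_p\le CMK^{-\sigma},\qquad \|u-P_Ku\|_p\le CMK^{-\sigma-1}.
\end{gathered}\tag{5}
$$
Data in $C^\kappa$ give unique global solutions, with $Du$ continuous in $(t,x)$. The map $\Phi_t$ is an area-preserving $C^{1,\kappa}$ diffeomorphism, and $\omega(t)\circ\Phi_t=\omega_0$. Each norm in Theorems A–C is locally bounded in time if it is initially finite. For fixed $t$, the solution map is continuous from $C^\kappa$ to $L^2$.

**The Beltrami equation** [2, Chapters 5 and 15]. If $\mu\in C^\kappa(\mathbb C)$ and $\|\mu\|_\infty<1$, then $\bar\partial F=\mu\,\partial F$ has a quasiconformal solution $F:\mathbb C\to\mathbb C$, unique up to postcomposition with a complex affine map. It is a $C^{1,\kappa}_{\rm loc}$ diffeomorphism, so $\partial F$ never vanishes. Solutions obey interior Schauder estimates.

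**The Córdoba–Strömberg theorem** [7]. The maximal operator over all planar rectangles of eccentricity at most $R\ge2$ has norm at most $C(\log R)^C$ on $L^2(\mathbb R^2)$.

For $\Lambda\ge1$ and periodic $f$, put
$$
\mathcal M_\Lambda f(x)=\sup\Big\{\int_{\mathbb R^2}\frac{|f(x+\rho Ah)|}{(1+|h|)^3}\,dh:\ \rho>0,\ A\in SL_2(\mathbb R),\ |A|\le\Lambda\Big\}.
$$
Splitting into dyadic shells in $h$ bounds $\mathcal M_\Lambda$ by the maximal operator with $R=2\Lambda^2$. Truncating $f$ to large balls transfers the estimate to the torus. Interpolation with $L^\infty$ then gives
$$
\|\mathcal M_\Lambda f\|_p\le C_\epsilon\Lambda^\epsilon\|f\|_p\qquad(2\le p\le\infty,\ \epsilon>0). \tag{6}
$$
For $p=\infty$ one may take $\epsilon=0$.

## 3. Winding and deformation

Identify $\mathbb R^2$ with $\mathbb C$, and write $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$.

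**Proposition 1 (winding inequality).** *Let $\Phi$ be a $C^{1,\kappa}$ diffeomorphism of $\mathbb C$ with $\det D\Phi=1$ and $\Phi-\mathrm{id}$ periodic. Put $b=\|\bar\partial\Phi\|_2$. Then $\partial\Phi$ has a continuous periodic argument $\theta$ satisfying*
$$
\|\theta\|_1\le Cb\sqrt{\log(2+b)},
$$
*where $C$ is absolute.*

*Proof.* Let $\mu=\bar\partial\Phi/\partial\Phi$. Then
$$
|\partial\Phi|^2(1-|\mu|^2)=1,\qquad \|\mu\|_\infty<1 .
$$

*Step 1: a holomorphic family.* Let $S$ be the periodic Beurling transform, defined by $S\bar\partial f=\partial f$ and $S1=0$. It is an isometry on mean-zero functions in $L^2$. For $|\zeta|<1/\|\mu\|_\infty$, a Neumann series gives a unique solution $g_\zeta\in L^2$ of
$$
g_\zeta=1+\zeta S(\mu g_\zeta),
$$
holomorphic in $\zeta$. We have $g_0=1$ and $g_1=\partial\Phi$. Put $c_\zeta=\langle\zeta\mu g_\zeta\rangle$, and note that $c_1=\langle\bar\partial\Phi\rangle=0$. Plancherel's theorem gives
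$$
\big\langle|g_\zeta|^2(1-|\zeta\mu|^2)\big\rangle=1-|c_\zeta|^2. \tag{7}
$$

We claim that $g_\zeta$ is continuous and never zero. Let $F$ be a quasiconformal solution of $\bar\partial F=\zeta\mu\,\partial F$. For each period $\tau$, the map $F(\cdot+\tau)\circ F^{-1}$ is complex affine and has no fixed point, so it is a translation. Thus $F$ is the sum of $Az+B\bar z$ and a periodic function. It follows that $\partial F=A+\zeta S(\mu\,\partial F)$, so $\partial F=Ag_\zeta$. Since $\partial F$ is continuous and never zero, the claim follows.

Schauder estimates for $F/A$ bound $g_\zeta$ in $C^\kappa$, locally uniformly in $\zeta$. Hence $\zeta\mapsto g_\zeta$ is holomorphic with values in $C(\mathbb T^2)$. Define $\log g_\zeta$ holomorphically with $\log g_0=0$, and set
$$
\theta=\operatorname{Im}\log g_1,\qquad H_\zeta=\log g_\zeta-\log g_1,\qquad h_\zeta=\operatorname{Re}H_\zeta,\qquad U(\zeta)=-2\langle h_\zeta\rangle .
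$$
The function $U$ is harmonic near the closed unit disc, and $U(1)=0$.

*Step 2: bounds on the unit circle.* For $|\zeta|=1$, (7) says that $\langle e^{2h_\zeta}\rangle\le1$. Therefore
$$
0\le\langle e^{2h_\zeta}-1-2h_\zeta\rangle\le U(\zeta).
$$
For real $h$, the number $E=e^{2h}-1-2h$ satisfies $|h|\le C(\sqrt E+E)$. So
$$
\langle|h_\zeta|\rangle\le C\big(\sqrt{U(\zeta)}+U(\zeta)\big)\qquad(|\zeta|=1). \tag{8}
$$
By the mean value property and Jensen's inequality,
$$
\int_{-\pi}^{\pi}U(e^{i\varphi})\,\frac{d\varphi}{2\pi}=U(0)=\langle\log|\partial\Phi|^2\rangle\le\log(1+b^2). \tag{9}
$$

Now differentiate (7) along real $\zeta=\rho$ at $\rho=1$. Since $c_1=0$,
$$
\langle\partial_\rho h_\rho\rangle\big|_{\rho=1}=\langle|g_1\mu|^2\rangle=b^2 .
$$
Hence $U(\rho)/(1-\rho^2)\to b^2$ as $\rho\uparrow1$. Poisson's formula reads
$$
\frac{U(\rho)}{1-\rho^2}=\int_{-\pi}^{\pi}\frac{U(e^{i\varphi})}{|e^{i\varphi}-\rho|^2}\,\frac{d\varphi}{2\pi}.
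$$
Fatou's lemma and $|e^{i\varphi}-1|\le|\varphi|$ now give
$$
\int_{-\pi}^{\pi}\frac{U(e^{i\varphi})}{\varphi^2}\,\frac{d\varphi}{2\pi}\le b^2. \tag{10}
$$

*Step 3: the conjugate function.* At each point of the torus, $H_1=0$ and $\operatorname{Im}H_0=-\theta$. The conjugate function formula gives
$$
\theta=-\int_{-\pi}^{\pi}h_{e^{i\varphi}}\cot(\varphi/2)\,\frac{d\varphi}{2\pi}.
$$
The integral converges absolutely because $h_1=0$. By (8) and Cauchy–Schwarz,
$$
\|\theta\|_1\le C\int_{-\pi}^{\pi}\frac{\sqrt U+U}{|\varphi|}\,d\varphi
\le C\Big(\int_{-\pi}^{\pi}\frac U{\varphi^2}\,d\varphi\Big)^{1/2}\Big(1+\int_{-\pi}^{\pi}U\,d\varphi\Big)^{1/2}.
$$
Inserting (9) and (10) completes the proof. ∎

**Proof of Theorem D.** Let $\theta_t$ be the argument of $\partial\Phi_t$ that is continuous in time and vanishes at $t=0$. Following [1], set
$$
\mathscr A(t)=\langle\omega_0\theta_t\rangle .
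$$
Two continuous arguments of $\partial\Phi_t$ differ by a constant, and $\langle\omega_0\rangle=0$. So Proposition 1 gives
$$
\mathscr A(t)\le C\|\omega_0\|_\infty\,Q(t)\sqrt{\log2Q(t)}. \tag{11}
$$

We next rederive the monotonicity found in [1]. View $u$ as $u_1+iu_2$, so that $\partial u=i\omega/2$. Put $z=(\bar\partial u)\circ\Phi_t$ and $\mu=\bar\partial\Phi_t/\partial\Phi_t$. Plancherel's theorem and area preservation give $\langle|z|^2\rangle=\langle\omega_0^2\rangle/4$. By the chain rule,
$$
\frac{\partial_t\partial\Phi_t}{\partial\Phi_t}=\frac{i\omega_0}2+z\,\frac{\overline{\bar\partial\Phi_t}}{\partial\Phi_t}. \tag{12}
$$
Taking imaginary parts yields
$$
\mathscr A'\ge\Big\langle\frac{\omega_0^2}2-|\omega_0||z||\mu|\Big\rangle
=\Big\langle\frac{\omega_0^2}4+|z|^2-|\omega_0||z||\mu|\Big\rangle .
$$
The last integrand is at least $\frac14\omega_0^2(1-|\mu|^2)$, and also at least $(|z|-|\omega_0|/2)^2$. Set $I(t)=\langle\omega_0^2|\partial\Phi_t|^{-2}\rangle$. With Cauchy–Schwarz we obtain
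$$
\mathscr A'\ge\frac I4\ge\frac{\|\omega_0\|_1^2}{4Q^2},\qquad
\mathscr A'\ge\big\langle(|z|-|\omega_0|/2)^2\big\rangle. \tag{13}
$$

Let $Z=\{t\ge0:Q(t)\le\lambda\}$. For every $t\in Z$, (11) and (13) give
$$
\frac{\|\omega_0\|_1^2}{4\lambda^2}\operatorname{meas}(Z\cap[0,t])\le\mathscr A(t)\le C\|\omega_0\|_\infty\lambda\sqrt{\log2\lambda}.
$$
Taking the supremum over $t\in Z$ proves (2).

Next, $\Delta\Pi=2\det Du=2(\omega^2/4-|\bar\partial u|^2)$. By (13) and Cauchy–Schwarz, $\|\Delta\Pi\|_1^2\le4\|\omega_0\|_2^2\,\mathscr A'$. Integrating and using (11) proves (3).

It remains to prove the limit. If the increasing function $\mathscr A$ is unbounded, then $Q(t)\to\infty$ by (11). Otherwise $\int_0^\infty I\,dt<\infty$. The real part of (12) gives
$$
|I'|\le2\|\omega_0\|_\infty^2\langle|z|\rangle\le\|\omega_0\|_\infty^3 .
$$
A nonnegative integrable Lipschitz function tends to zero. Hence $Q^2\ge\|\omega_0\|_1^2/I\to\infty$. ∎

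## 4. Dyadic blocks that move with the fluid

Let $k_\nu$ be the Schwartz function with $\int k_\nu(h)e^{i\xi\cdot h}\,dh=\chi(\xi-e_\nu)$. Define
$$
W_j^\nu(t,a)=\int_{\mathbb R^2}k_\nu(h)\,\omega\big(t,\Phi_t(a)+2^{-j}D\Phi_t(a)h\big)\,dh .
$$
Then $W_j^\nu(0)=\Delta_j^\nu\omega_0$. Also put
$$
L_t(a)=\sup_{0\le\tau\le t}|D\Phi_\tau(a)|,
$$
$$
E^\nu(t,\lambda)=\Big\{a:\ \lambda\le|D\Phi_t(a)|\le2\lambda,\ \ |D\Phi_t(a)^{-T}e_\nu|\ge\tfrac23|D\Phi_t(a)|\Big\}.
$$
Every $A\in SL_2(\mathbb R)$ satisfies $\max_\nu|A^{-T}e_\nu|\ge|A|/\sqrt2>\frac23|A|$. So the two sets $E^\nu(t,\lambda)$ cover $\{\lambda\le|D\Phi_t|\le2\lambda\}$.

The next lemma says that a moving block is almost conserved, and that it is small wherever the flow has stretched it strongly.

**Lemma 2.** *Assume (4), and suppose $\|\omega(\tau)\|_{B^\sigma_p}\le M$ for $0\le\tau\le t$. For $\Lambda\ge1$, $\lambda\ge1/2$ and $\epsilon>0$,*
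$$
\|W_j^\nu(t)-\Delta_j^\nu\omega_0\|_{L^p(\{L_t\le\Lambda\})}\le CtM^2\Lambda^{\sigma+3}2^{-j(\sigma+\kappa)}, \tag{14}
$$
$$
\|W_j^\nu(t)\|_{L^p(E^\nu(t,\lambda))}\le C_\epsilon\lambda^{\epsilon-\sigma}2^{-j\sigma}\|\omega(t)\|_{B^\sigma_p}. \tag{15}
$$
*The constants depend only on the exponents. For $p=\infty$ one may take $\epsilon=0$.*

*Proof.* Write $N=2^j$, $x=\Phi_\tau(a)$ and $A=D\Phi_\tau(a)$. Then
$$
W_j^\nu(\tau,a)=\int_{\mathbb R^2}\omega\phi\,dy,\qquad \phi(\tau,y)=N^2k_\nu\big(NA^{-1}(y-x)\big).
$$
This pairing involves only frequencies $\xi\in NA^{-T}B(e_\nu,1/4)$. They satisfy
$$
|\xi|\ge\frac{3N}{4|A|},\qquad |\xi|\ge N\Big(|A^{-T}e_\nu|-\frac{|A|}4\Big). \tag{16}
$$

If $\tau=t$ and $a\in E^\nu(t,\lambda)$, the second bound gives $|\xi|>N\lambda/4$. Thus $P_{N\lambda}\omega$ does not contribute, and
$$
|W_j^\nu(t,a)|\le C\mathcal M_{2\lambda}(\omega-P_{N\lambda}\omega)(\Phi_t(a)).
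$$
Area preservation, (5) and (6) give (15).

To prove (14), suppose $L_t(a)\le\Lambda$ and $\tau\le t$. Let $v(y)=u(x)+Du(x)(y-x)$. Direct differentiation shows that $\partial_\tau\phi+v\cdot\nabla\phi=0$. The weak form of the vorticity equation therefore gives
$$
\partial_\tau W_j^\nu=\int\omega\,(u-v)\cdot\nabla\phi\,dy .
$$
Write $f^\flat=P_{N/\Lambda}f$ and $f^\sharp=f-f^\flat$. The tempered distribution $\omega^\flat(u^\flat-v)$ has spectrum in $|\xi|\le N/(2\Lambda)$. By (16), its pairing with $\nabla\phi$ vanishes. Since $\operatorname{div}u^\sharp=0$, we are left with
$$
\partial_\tau W_j^\nu=\int\omega^\sharp(u-v)\cdot\nabla\phi\,dy-\int(u^\sharp\cdot\nabla\omega^\flat)\,\phi\,dy .
$$

At $y=x+Ah/N$ we have
$$
|u-v|\le CM(\Lambda|h|/N)^{1+\kappa},\qquad |\nabla\phi|\le N^3\Lambda|\nabla k_\nu(h)| .
$$
Also $\|\nabla\omega^\flat\|_\infty\le CMN^{1-\kappa}$. Consequently
$$
|\partial_\tau W_j^\nu(\tau,a)|\le CM\big(\Lambda^{2+\kappa}N^{-\kappa}\mathcal M_\Lambda\omega^\sharp+N^{1-\kappa}\mathcal M_\Lambda u^\sharp\big)(\Phi_\tau(a)).
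$$
By (5), $\|\omega^\sharp\|_p\le CM(\Lambda/N)^\sigma$ and $\|u^\sharp\|_p\le CM(\Lambda/N)^{\sigma+1}$. Apply (6) with $\epsilon=1-\kappa$. The right side then has $L^p(da)$ norm at most $CM^2\Lambda^{\sigma+3}N^{-\sigma-\kappa}$. Integration in $\tau$ gives (14). ∎

## 5. Rough data

**Definition.** A continuous function $f$ is *$r$-rough* if there is $c>0$ such that, for $\nu=1,2$ and all large $n$,
$$
\Big|\Big\{a:\ \frac1n\sum_{j=n}^{2n-1}2^{jr}|\Delta_j^\nu f(a)|<c\Big\}\Big|\le2^{-n/16}. \tag{17}
$$

The left side is lower semicontinuous in $f\in C(\mathbb T^2)$. Hence the $r$-rough functions form a Borel set. Such functions are nonzero.

**Lemma 3.** *Let $r>0$.*

*(a) For every continuous $f$ and $\varepsilon\ne0$, the function $f+\varepsilon F_r$ is almost surely $r$-rough. If $f$ is smooth, this holds for every choice of signs.*

*(b) If $G$ is almost surely continuous and $a_m\ge c|m|^{-r-1}$ for large $|m|$, then $G$ is almost surely $r$-rough.*

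*Proof.* We have
$$
\Delta_j^\nu F_r(a)=\tfrac12\epsilon_{j,\nu}2^{-jr}e^{i2^ja_\nu}.
$$
This proves the assertion for smooth $f$, whose blocks decay faster than any power of $2^{-j}$.

Now let $Y$ be either random function, and fix $a$ and $\nu$. We claim that for some $c_0>0$ independent of $a$, the events
$$
\{2^{jr}|\Delta_j^\nu Y(a)|\ge c_0\}
$$
are independent and, for large $j$, have probability at least $1/2$.

In case (a) this follows from $\max_\pm|z\pm w|\ge|w|$. In case (b), different values of $j$ use disjoint sets of frequency pairs $\pm m$, and no block contains both $m$ and $-m$. So the variables $2^{jr}\Delta_j^\nu G(a)$ are independent rotation-invariant complex Gaussians. Their variances are bounded below, which proves the claim.

By Hoeffding's inequality, the probability that fewer than $n/4$ of these events occur for $n\le j<2n$ is at most $e^{-n/8}$. Thus, with $c=c_0/4$, the measure in (17) has expectation at most $2^{-n/8}$. Markov's inequality and the Borel–Cantelli lemma finish the proof. ∎

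In the rest of this section, constants may depend on $\omega_0$ and on the exponents, but not on time or on $\lambda,\Lambda,M,n$. Put
$$
E(t,\lambda,\Lambda)=\{a:\ \lambda\le|D\Phi_t(a)|\le2\lambda,\ L_t(a)\le\Lambda\}.
$$

**Lemma 4.** *Under the hypotheses of Lemma 2, let $p<\infty$ and $q<\sigma\le r\le\sigma+\kappa/2$. Suppose $\omega_0$ is $r$-rough. Then for $\lambda,\Lambda\ge1$ and $n\ge n_0(\omega_0)$,*
$$
|E(t,\lambda,\Lambda)|^{1/p}\le C\Big(4^{n(r-\sigma)}\lambda^{-q}\|\omega(t)\|_{B^\sigma_p}+tM^2\Lambda^{\sigma+3}2^{-n\kappa/2}+2^{-n/(16p)}\Big). \tag{18}
$$

*Proof.* Remove the exceptional set in (17) from $E^\nu(t,\lambda)\cap\{L_t\le\Lambda\}$. On what remains,
$$
c\le\frac1n\sum_{j=n}^{2n-1}2^{jr}\big(|W_j^\nu(t)|+|W_j^\nu(t)-\Delta_j^\nu\omega_0|\big).
$$
Take $L^p$ norms over this set and apply Lemma 2 with $\epsilon=\sigma-q$. This gives the first two terms in (18). The removed set gives the third. Then sum over $\nu$. ∎

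We will use the following observation, proved by summing over dyadic $\lambda$. If $h\ge0$ and $\beta>2$, then
$$
|\{\lambda\le h\le2\lambda\}|\le C(\lambda_0/\lambda)^\beta\ \text{ for all }\lambda\ge\lambda_0
\quad\Longrightarrow\quad\|h\|_2\le C'\lambda_0. \tag{19}
$$

**Proposition 5 (the endpoint norm).** *Let $2\le p<\infty$ and $s>2/p$. If $\omega_0\in B^s_p$ is $s$-rough, then for each $q<s$,*
$$
\|\omega(t)\|_{B^s_p}\ge c_q\,Q(t)^q\qquad(t\ge0). \tag{20}
$$
*The solution escapes in $B^s_p$ with exponent $s/3$.*

*Proof.* Since $Q\ge1$, we may assume $q>2/p$. Fix $t$. In (18), take $r=\sigma=s$ and $\Lambda=\|L_t\|_\infty$, and let $n\to\infty$. This gives
$$
|\{\lambda\le|D\Phi_t|\le2\lambda\}|\le C\lambda^{-qp}\|\omega(t)\|_{B^s_p}^p .
$$
By (19), $Q(t)\le C(1+\|\omega(t)\|_{B^s_p}^{1/q})$. Since $\|\omega(t)\|_{B^s_p}\ge c\|\omega_0\|_p>0$, we obtain (20).

The norm tends to infinity by Theorem D. Given $0<\gamma<s/3$, choose $q\in(3\gamma,s)$. By (2) and (20), the times at which the norm is at most $T^\gamma$ have measure $O(T^{3\gamma/q}\sqrt{\log T})=o(T)$. ∎

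Below the endpoint we cannot let $n\to\infty$. As in [15], we instead choose the block according to the time.

**Proposition 6 (weaker norms).** *Let $2\le p\le\infty$, $s>2/p$ and $0<\gamma<s/3$. There is $\delta=\delta(s,p,\gamma)\in(0,s-2/p)$ such that (1) holds for every $(s+\delta)$-rough $\omega_0\in B^{s-\delta}_p$.*

*Proof.* The case $p=\infty$ follows from that of a large finite $p$, since $B^\sigma_\infty\subset B^\sigma_p$. So let $p<\infty$.

*Step 1: parameters.* Choose $q_0,q,\kappa$ with
$$
\max(3\gamma,2/p)<q_0<q<s,\qquad 0<\kappa<\min(1,q-2/p).
$$
Put
$$
b_1=\max\Big(16ps,\frac{6s+8}\kappa\Big),\qquad b_2=\max\Big(1,\frac{1+\gamma(p+1)}{q_0p-2}\Big).
$$
Choose $0<\delta<\min(s-q,\kappa/4)$ so small that $\eta=4b_1\delta$ satisfies
$$
\eta\le q-q_0,\qquad \gamma+b_2\eta<q/3. \tag{21}
$$
Set $\sigma=s-\delta$ and $r=s+\delta$. The hypotheses of Lemma 4 on the exponents then hold.

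Suppose that (1) fails for some large $T$. Then we may take $M=T^\gamma$ on $[0,T]$. For $\Lambda\ge T$, apply (18) with $n=\lceil b_1\log_2\Lambda\rceil$. We have $4^{n(r-\sigma)}\le C\Lambda^\eta$. Since $TM^2\le\Lambda^{1+s}$, the choice of $b_1$ makes each of the last two terms in (18) at most $\Lambda^{-s}$. Hence
$$
|E(t,\lambda,\Lambda)|\le C\big(T^\gamma\Lambda^\eta\lambda^{-q}\big)^p
\qquad(t\le T\le\Lambda,\ \ 1\le\lambda\le\Lambda). \tag{22}
$$

*Step 2: particles with very large deformation.* By (5), $\|Du\|_\infty\le CT^\gamma$ on $[0,T]$. Divide $[0,T]$ into at most $CT^{1+\gamma}$ intervals $[t_k,t_{k+1}]$, on each of which $|D\Phi_t(a)|$ changes by a factor of at most $2$ for every $a$.

If $L_T(a)>\Lambda$, consider the first time at which $|D\Phi_t(a)|=\Lambda$. It lies in some $[t_k,t_{k+1}]$, and then $a\in E(t_k,\Lambda/2,\Lambda)$. By (21) and (22),
$$
|\{L_T>\Lambda\}|\le CT^{1+\gamma(p+1)}\Lambda^{-q_0p}\qquad(\Lambda\ge T).
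$$
Sum over dyadic $\Lambda\ge T^{b_2}$. Since $q_0p>2$, the choice of $b_2$ gives
$$
\big\langle L_T^2\,\mathbf 1_{\{L_T>T^{b_2}\}}\big\rangle\le CT^{1+\gamma(p+1)-b_2(q_0p-2)}\le C. \tag{23}
$$

*Step 3: the remaining particles.* Put $\lambda_0=T^{(\gamma+b_2\eta)/q}$. Apply (22) with $\Lambda=T^{b_2}$, and then (19) to $h=|D\Phi_t|\mathbf 1_{\{L_T\le T^{b_2}\}}$. Together with (23), this yields
$$
Q(t)\le C\lambda_0\qquad\text{for all }t\in[0,T].
$$
Now (2) gives $T\le C\lambda_0^3\sqrt{\log T}$. By (21), this is impossible for large $T$. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** (i) We may assume $\gamma>0$. For each $\delta\in(0,s)$, the function $G$ almost surely belongs to $B^{s-\delta}_\infty$ and is $(s+\delta)$-rough, by Lemma 3(b). Apply Proposition 6 with $p=2$, and use $H^\sigma\subset B^\sigma_2$. The embedding constant is absorbed by starting from a slightly larger $\gamma$. The Hölder statement is the case $p=\infty$.

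(ii) By the strong law of large numbers, $\sup_j4^{-j}\sum_{|m|\le2^j}|g_m|^2<\infty$ almost surely. Hence $G\in B^s_2$ almost surely. It is almost surely $s$-rough by Lemma 3(b), so Proposition 5 applies.

Let $R_k$ be the Borel set of $s$-rough functions with $B^s_2$ norm at most $k$. Every orbit starting in $R_k$ eventually leaves it forever. By Poincaré recurrence, $R_k$ is null for every invariant probability measure. But $G\in\bigcup_kR_k$ almost surely. ∎

**Proof of Theorem B.** We have $X\subset B^s_p$. Take $\delta$ from Proposition 6. Lemma 3(a) gives (1) almost surely, and for every choice of signs when $f$ is smooth.

The series $F_{s+\delta}$ converges absolutely in $X$, so its law is compactly supported in $X$. This law gives full mass to every translate of the Borel set of $(s+\delta)$-rough data. That is the definition of prevalence. In particular, rough data are dense.

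For fixed $t$, each Littlewood–Paley block of $\omega(t)$ depends continuously on $\omega_0\in X$. So $\|\omega(t)\|_{B^{s-\delta}_p}$ is lower semicontinuous in $\omega_0$, and
$$
\bigcap_{n\ge1}\ \bigcup_{t\ge n}\big\{\omega_0\in X:\ \|\omega(t)\|_{B^{s-\delta}_p}>t^\gamma\big\}
$$
is a $G_\delta$ set. It contains all $(s+\delta)$-rough data, by (1) and local boundedness of the norm in time. Hence it is dense. ∎

## 7. Proof of Theorem C

For $f\in X\subset B^s_\infty$, define
$$
\varrho(f)=\min_{\nu=1,2}\ \inf_{V}\ \limsup_{j\to\infty}\ 2^{js}\sup_V|\Delta_j^\nu f|,
$$
where $V$ runs over a countable basis of nonempty open subsets of $\mathbb T^2$. Since $|\varrho(f)-\varrho(g)|\le C\|f-g\|_X$, the set $\mathcal O=\{\varrho>0\}$ is open.

*Growth on $\mathcal O$.* Fix $t$, and let $\ell=\|D\Phi_t\|_\infty$ be attained at $a_0$. For some $\nu$, the set $E^\nu(t,\ell/2)$ contains a basic neighborhood $V$ of $a_0$. Apply Lemma 2 with $p=\infty$, $\sigma=s$, $\epsilon=0$ and $\Lambda=\|L_t\|_\infty$. It gives
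$$
2^{js}\sup_V|\Delta_j^\nu\omega_0|\le C\ell^{-s}\|\omega(t)\|_{B^s_\infty}+O_t(2^{-j\kappa}).
$$
Letting $j\to\infty$, we obtain
$$
\|\omega(t)\|_X\ge c\,\varrho(\omega_0)\,\|D\Phi_t\|_\infty^s\ge c\,\varrho(\omega_0)\,Q(t)^s .
$$
By Theorem D, every solution starting in $\mathcal O$ escapes with exponent $s/3$.

*Density for $\alpha<1$.* Here $X=B^s_\infty$, and $F_s$ is bounded in $X$ uniformly in the signs. By Lemma 3, $f+\varepsilon F_s$ is $s$-rough for some choice of signs. An $s$-rough function has $\varrho>0$, because the exceptional set in (17) cannot cover a given $V$ for large $n$. So $\mathcal O$ is dense.

*Density for $\alpha=1$.* Now $s$ is an integer and $X=W^{s,\infty}$. The series $F_s$ does not belong to $X$, so we use a spatially localized substitute.

Let $(y_l)_{l\ge1}$ be dense in $\mathbb T$, and put
$$
I_l=[y_l-4^{-l},\,y_l+4^{-l}],\qquad J_l=I_l\setminus\bigcup_{l'>l}I_{l'} .
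$$
The sets $J_l$ are disjoint, and $J_l$ fills at least two thirds of $I_l$. Let $w_l$ be the mean-zero periodic function with $w_l^{(s)}=\mathbf 1_{J_l}-\langle\mathbf 1_{J_l}\rangle$. For any signs $\epsilon_l$, the series $w=\sum_l\epsilon_lw_l$ converges uniformly, and $|w^{(s)}|\le2$. Thus $\|w\|_X\le C$.

Regard $w_l$ as a function of $x_1$. Taking Fourier series gives
$$
2^{js}\Delta_j^1w_l(x)=i^{-s}\int_{\mathbb R}\mathbf 1_{J_l}(x_1-2^{-j}z)\,\psi(z)\,dz,
\qquad
\psi(z)=\frac1{2\pi}\int e^{iz\xi}\,\frac{\chi((\xi-1)e_1)}{\xi^s}\,d\xi .
$$
Since $5/4<\pi/2$, we have $\operatorname{Re}\psi\ge c_0>0$ on $[-1,1]$. Take $j=2l$ and $x_1=y_l$. The range $|z|\le1$ contributes at least $4c_0/3$ to the real part of the integral. The other periodic copies of $J_l$ contribute $o(1)$, since $\psi$ is Schwartz. Hence, for large $l$,
$$
2^{2ls}|\Delta_{2l}^1w_l(y_l,x_2)|\ge c_0. \tag{24}
$$

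Fix $f\in X$ and $\varepsilon>0$. For each $V$ and $n$, consider the sign sequences such that
$$
2^{js}\sup_V|\Delta_j^1(f+\varepsilon w)|>c_0\varepsilon/2\qquad\text{for some }j\ge n .
$$
They form an open subset of $\{\pm1\}^{\mathbb N}$. This subset is also dense. Indeed, the line $x_1=y_l$ meets $V$ for arbitrarily large $l$. By (24), one of the two choices of $\epsilon_l$ then gives the inequality with $j=2l$, whatever the other signs are.

By Baire's theorem, one sign sequence works for all $V$ and $n$. Choose $\widetilde w(x_2)$ in the same way for $\nu=2$. The operator $\Delta_j^1$ annihilates functions of $x_2$, and $\Delta_j^2$ annihilates functions of $x_1$. Therefore
$$
\varrho\big(f+\varepsilon w(x_1)+\varepsilon\widetilde w(x_2)\big)\ge c_0\varepsilon/2>0 .
$$
Since $\varepsilon$ is arbitrary, $\mathcal O$ is dense. ∎
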